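\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,lmodern}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\ub}{\bar u}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}_\lambda}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sW}{\mathsf{W}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On the stability and instability of steady flows with flux and
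circulation in two-dimensional exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady Navier--Stokes flows with flux $\Phi$ and circulation $\mu$
outside a planar obstacle, without symmetry assumptions. For
$\Phi\in(-2\pi,6\pi)\setminus\{0\}$ and $\mu$ small relative to $\Phi$, they
attract $L^2$-perturbations of any size, although the usual energy inequality
fails when $\mu\neq0$. The restriction $\Phi\neq0$ cannot be removed: every
exterior domain carries arbitrarily small unstable flows. For small $\Phi$ and
$\mu$, we show that the transition between local stability and instability
occurs asymptotically at $|8\pi\Phi/\mu^2-1|=\tau$, where
$\tau\in[\frac14,\frac23)$ depends only on the obstacle. In particular, the
slowly rotating flow is locally stable around an obstacle of any shape.
\end{abstract}

\paragraph{MSC class} 35Q30, 35B35, 76D05

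\section{Introduction}

Let $B\subset\R^2$ be a bounded simply connected Lipschitz domain containing
the origin, and let $\Omega=\R^2\setminus\bar B$. We are interested in the
solutions of
\begin{equation}\label{eq:ns}
\partial_tu+u\cdot\nabla u=\Delta u-\nabla p\,,\qquad \dv u=0\,,\qquad
u|_{\partial\Omega}=u^*\,,
\end{equation}
which differ from a steady solution $\ub$ by a field of finite energy. The
basic steady solutions vanishing at infinity are
\[
\ub_{\Phi,\mu}=\frac{\Phi\,x+\mu\,x^\perp}{2\pi|x|^2}\,,
\]
with flux $\Phi$ and circulation $\mu$. They decay at the critical rate
$|x|^{-1}$, for which the planar Hardy inequality fails by a logarithm.

Guillod \cite{Gu} proved that $\ub$ attracts every $L^2$-perturbation if, for
some $\delta<1$,
\begin{equation}\label{eq:guillod}
(v\cdot\nabla v,\ub)\le\delta\|\nabla v\|^2
\end{equation}
for all solenoidal $v$ vanishing on $\partial\Omega$. Using an inequality of
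Russo \cite{Ru}, he verified \eqref{eq:guillod} for small subcritical
perturbations of $\ub_{\Phi,0}$ with $|\Phi|<2\pi$. He also showed that
\eqref{eq:guillod} fails for $\ub_{0,\mu}$ whenever $\mu\neq0$.

To our knowledge, the stability results with $\mu\ne0$ either impose a symmetry
on the perturbation, as in \cite{Gu}, or concern small perturbations outside a
disk or an almost circular obstacle. Maekawa \cite{M1} treated $\ub_{0,\mu}$
outside a disk for small $\mu$, and in \cite{M2} added a small flux for data in
$L^2\cap L^q$, $q<2$. Higaki treated obstacles close to a disk \cite{H1}, and
the disk with small $\mu$ and small $\Phi\le0$ \cite{H2}. The case $\Phi>0$ and
the case of a general obstacle are stated as open problems in
\cite[Remark 1.2]{H2}. For fast rotation with a slip condition, see \cite{LZZ}.

We first extend the theorem of \cite{Gu} to flows with circulation, still for
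arbitrary obstacles and arbitrarily large perturbations
(Theorem~\ref{thm:global}). The proof uses a Lyapunov functional which is
equivalent to the energy but is not quadratic. As a consequence, the logarithm
in the subcritical condition of \cite{Gu} can be dropped for $0<|\Phi|<2\pi$
(Corollary~\ref{cor:main}).

By analogy with three dimensions, one would then expect every small critically
decaying flow to be stable. We show that this is false, and we locate the
threshold among the small flows $\ub_{\Phi,\mu}$ in every exterior domain
(Theorem~\ref{thm:threshold}). Up to the transition curves, this answers the two
questions of \cite{H2} as far as $L^2$-stability is concerned. Instabilities of
rotating flows with a radial component are known in the inviscid regime
\cite{IM}. The one found here occurs at arbitrarily small Reynolds number.

\paragraph{Notations}
After a rescaling, which preserves $\Phi$, $\mu$ and $L^2$-norms, we assume
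$\sup_B|x|=1$. We write $x^\perp=Jx=(-x_2,x_1)$, $r=|x|=\e^s$,
$\omega=\curl v$, and $\|\cdot\|$ for the $L^2$-norm. Fields in
$L^2_\sigma(\Omega)$ and in $V=\{v\in H^1_0(\Omega):\dv v=0\}$ are extended by
zero; see \cite{Ga} for these spaces. For $g\in V'$ we set
$\|g\|_*=\sup\{|\langle g,\varphi\rangle|:\|\nabla\varphi\|\le1\}$.

Every circle $|x|=r<1$ meets $B$. The Poincar\'e inequality on these circles and
the logarithmic Hardy inequality for $r>1$ give, with an absolute constant,
\begin{equation}\label{eq:hardy}
\|v/\varpi\|\le C\|\nabla v\|\,,\qquad\varpi(x)=|x|(1+\log_+|x|)\,,\qquad v\in V.
\end{equation}
Since $\ub_{\Phi,\mu}$ is irrotational in $\Omega$,
\begin{equation}\label{eq:irrot}
(\ub_{\Phi,\mu}\otimes v+v\otimes\ub_{\Phi,\mu},\nabla\varphi)
=-(\omega\,\ub_{\Phi,\mu}^\perp,\varphi)\,,\qquad v,\varphi\in V.
\end{equation}
Finally, fix a smooth radial $\zeta$ equal to $1$ for $r\le1$ and to $0$ for
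$r\ge2$. For $v=\nabla^\perp\psi$ let
\[
T_Rv=\nabla^\perp\big[(1-\zeta(x/R))(\psi-\psi_R)\big]\,,
\]
where $\psi_R$ is the mean of $\psi$ on $\{R<r<2R\}$. This field vanishes for
$r\le R$ and equals $v$ for $r\ge2R$. In between, its $L^2$-norm is bounded by
$C$ times that of $v$.

\section{Main results}

We impose \eqref{eq:guillod} only after the circulation has been removed.

\begin{hyp}\label{hyp}
The steady solution is $\ub=\ub_{\Phi,\mu}+\ub_1$ with
$\ub_1\in L^\infty(\Omega)$, and there are $N\ge\max(1,|\Phi|)$ and
$\delta\in[0,1)$ such that, for all $v\in V$,
\begin{equation}\label{eq:hyp}
\big\||\ub_1|\,v\big\|\le N\|\nabla v\|\,,\qquad
(v\cdot\nabla v,\ub-\ub_{0,\mu})\le\delta\|\nabla v\|^2\,.
\end{equation}
\end{hyp}

\begin{rem}
By \eqref{eq:hardy}, the first condition holds for some $N$ if $\varpi|\ub_1|$
is bounded. By the counterexample in \cite{Gu} and Lemma~\ref{lem:flux}, such a
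flow violates \eqref{eq:guillod} as soon as $\mu\neq0$. For flows of this form,
the theorem of \cite{Gu} is therefore the case $\mu=0$ of
Theorem~\ref{thm:global}.
\end{rem}

\begin{defn}
A weak solution for the perturbation $v=u-\ub$ is a field
$v\in C([0,\infty);L^2_\sigma)\cap L^2_{\rm loc}([0,\infty);V)$ with $v(0)=v_0$
and
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}(v,\varphi)=(\mathbb T,\nabla\varphi)\quad
\text{for all }\varphi\in V,\qquad
\mathbb T=-\nabla v+\ub\otimes v+v\otimes\ub+v\otimes v\,.
\end{equation}
\end{defn}

Since $\ub$ is bounded, the classical two-dimensional theory
\cite[Chapter III]{Te} gives a unique weak solution for each
$v_0\in L^2_\sigma(\Omega)$. It satisfies $\partial_tv\in L^2_{\rm loc}(V')$ and
\begin{equation}\label{eq:energy}
\frac12\frac{\mathrm d}{\mathrm dt}\|v\|^2+\|\nabla v\|^2=(v\cdot\nabla v,\ub)\,.
\end{equation}

\begin{thm}\label{thm:global}
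There is $c>0$, depending only on $N$, with the following property. If
Hypothesis~\ref{hyp} holds and $|\mu|\le c(1-\delta)|\Phi|$, then for every
$v_0\in L^2_\sigma(\Omega)$
\begin{equation}\label{eq:apriori}
\|v(t)\|^2+2(1-\delta)\int_0^t\|\nabla v\|^2\le3\|v_0\|^2
\qquad\text{for all }t\ge0\,,
\end{equation}
and $\|v(t)\|\to0$ as $t\to\infty$.
\end{thm}

\begin{cor}\label{cor:main}
Let $\Phi\in(-2\pi,6\pi)\setminus\{0\}$. There are $\varepsilon>0$ and
$\delta<1$, depending only on $\Phi$, such that the conclusions of
Theorem~\ref{thm:global} hold for every steady solution $\ub$ satisfying one of
the following conditions:
\begin{enumerate}
\item[(i)] $|\mu|+\sup_\Omega\varpi\,|\ub-\ub_{\Phi,\mu}|\le\varepsilon$ for
some $\mu$;
\item[(ii)] $\Phi\neq5\pi$ and
$\sup_\Omega|x|\,|\ub-\ub_{\Phi,0}|\le\varepsilon$.
\end{enumerate}
\end{cor}

The next theorem shows that (ii) does not imply stability when $\Phi=0$, in any
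domain.

\begin{thm}\label{thm:threshold}
There is $\tau=\tau(\Omega)\in[\frac14,\frac23)$, equal to $\frac14$ when $B$ is
the unit disk, with the following property. Let $\varepsilon>0$, let $\mu\neq0$,
and let $|\Phi|+|\mu|$ be small enough in terms of $\varepsilon$ and $\Omega$.
\begin{enumerate}
\item[(a)] If $|8\pi\Phi/\mu^2-1|\ge\tau+\varepsilon$, there are
$\varepsilon_1,C>0$ such that, for every steady solution $\ub$ and every
$v_0\in L^2_\sigma(\Omega)$ with
$\sup_\Omega\varpi|\ub-\ub_{\Phi,\mu}|+\|v_0\|\le\varepsilon_1$,
\[
\sup_{t\ge0}\|v(t)\|^2+\int_0^\infty\|\nabla v\|^2\le C\|v_0\|^2\,,\qquad
\lim_{t\to\infty}\|v(t)\|=0\,.
\]
\item[(b)] If $|8\pi\Phi/\mu^2-1|\le\tau-\varepsilon$, the linearization at
$\ub=\ub_{\Phi,\mu}$ has an eigenvalue $\lambda$ with $\re\lambda>0$ and
$|\lambda|=\exp(-16\pi^2/|\mu|+O(1))$, and $\ub$ is not Lyapunov stable in
$L^2$. If $\partial\Omega$ is smooth, the set of $v_0$ for which
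$\|v(t)\|\to0$ is meagre in $L^2_\sigma(\Omega)$.
\end{enumerate}
\end{thm}

\begin{rem}
For every obstacle, (a) contains all small flows with $\Phi\le0$ and $\mu\ne0$,
and (b) contains all small flows with $\Phi=\mu^2/8\pi\neq0$. For the disk, the
unstable region is asymptotically $3\mu^2<32\pi\Phi<5\mu^2$. Hence, in a result
like that of \cite{M2}, the smallness of the flux cannot be uniform in $\mu$.

We do not know whether the flows in (a) attract large perturbations when
$|\mu|>c|\Phi|$; this includes the purely rotating flow. We also leave open the
fluxes outside $(-2\pi,6\pi)$, and the value $5\pi$ in
Corollary~\ref{cor:main}(ii).
\end{rem}

\section{Conditions for the validity of the hypothesis}

We first sharpen Russo's inequality on one side. As in \cite{CM}, we use the
Fourier transform in $s=\log r$.

\begin{lem}\label{lem:flux}
For $v\in V$ and $\Phi\in\R$, we have
$(v\cdot\nabla v,\ub_{\Phi,0})\le
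\max\big(-\frac{\Phi}{2\pi},\frac{\Phi}{6\pi}\big)\|\nabla v\|^2$.
\end{lem}

\begin{proof}
We may assume that $v$ is smooth and compactly supported in $\Omega$. We must
show that
\[
I=(v\cdot\nabla v,x/|x|^2)=\int\frac{v_r^2-v_\theta^2}{r^2}\rd x
\]
lies between $-\|\omega\|^2$ and $\frac13\|\omega\|^2$. Both quadratic forms are
diagonal in the angular modes. In the mode $0$, $I=-2\pi\int v_\theta^2\rd s$
and $\|\omega\|^2=2\pi\int(v_\theta^2+(\partial_sv_\theta)^2)\rd s$.

In a mode $n\ne0$, the stream function is $rp(s)\e^{in\theta}$ with
$p\in C_0^\infty(\R)$. If $k$ is the variable dual to $s$, the two forms have
the symbols
\[
n^2-1-k^2\qquad\text{and}\qquad(n^2-1+k^2)^2+4k^2\,.
\]
Their ratio lies in $[-\frac14,0]$ for $|n|=1$, and in $[-\frac13,\frac13]$ for
$|n|\ge2$.
\end{proof}

\begin{lem}\label{lem:critical}
Let $\Phi\in(-2\pi,6\pi)\setminus\{0,5\pi\}$. If $\ub$ is a steady solution with
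$|x||\ub-\ub_{\Phi,0}|\le\varepsilon$ and $\varepsilon$ is small, then there are
$\tilde\Phi,\mu$ such that
\[
|\tilde\Phi-\Phi|+|\mu|+\sup_\Omega\varpi|\ub-\ub_{\tilde\Phi,\mu}|\le C\varepsilon\,.
\]
The constant and the required smallness depend only on $\Phi$.
\end{lem}

\begin{proof}
Let $\tilde u=\ub-\ub_{\Phi,0}$ and $\beta=\Phi/2\pi$. Interior estimates on
dyadic annuli give $|\nabla^j\tilde u|\le C_j\varepsilon r^{-1-j}$ for $r\ge2$.
The bounded function $\Xi=r^2\curl\ub$ satisfies
\[
\big[(\partial_s-2)^2-\beta(\partial_s-2)+\partial_\theta^2\big]\Xi
=r\tilde u_r(\partial_s-2)\Xi+r\tilde u_\theta\,\partial_\theta\Xi\,.
\]
The symbol of the left-hand side is $4+2\beta-n^2-k^2-i(4+\beta)k$. It does not
vanish, since $4+2\beta\in(2,10)\setminus\{4,9\}$. So for some $\nu\in(0,1)$
this operator is invertible from $\e^{\pm\nu s}H^2$ to $\e^{\pm\nu s}L^2$ on the
cylinder, and the two inverses agree on the intersection.

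Let $\vartheta(s)$ be a smooth step, equal to $0$ for $s\le1$ and to $1$ for
$s\ge2$. Then $\vartheta\Xi\in\e^{\nu s}H^2$ solves the same equation, with
$\tilde u$ restricted to $s\ge1$ and with an $O(\varepsilon)$ source supported
in $1\le s\le2$. The Neumann series for its solution converges for both weights.
Hence $\vartheta\Xi=O(\varepsilon)$ in $\e^{-\nu s}H^2$, and so
$|\curl\ub|\le C\varepsilon r^{-2-\nu}$ for $r\ge2$.

The field $\vartheta\tilde u$ vanishes at infinity, and its divergence and curl
are $O(\varepsilon(1+r)^{-2-\nu})$. By the Biot--Savart formula,
$\vartheta\tilde u=\ub_{\Phi',\mu}+O(\varepsilon r^{-1-\nu})$ for $r\ge1$, with
$|\Phi'|+|\mu|\le C\varepsilon$. Take $\tilde\Phi=\Phi+\Phi'$. For $r\le\e^2$
the claimed bound follows from the assumption.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In case (i), Lemma~\ref{lem:flux} and \eqref{eq:hardy} give
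Hypothesis~\ref{hyp} with $N=6\pi$ and
$\delta=\max(-\frac\Phi{2\pi},\frac\Phi{6\pi})+C\varepsilon$. So
Theorem~\ref{thm:global} applies for small $\varepsilon$. In case (ii), the same
argument applies with the flux $\tilde\Phi$ of Lemma~\ref{lem:critical}.
\end{proof}

\section{A modified energy inequality}

In this section we prove \eqref{eq:apriori}. For $\mu=0$ it follows from
\eqref{eq:energy}, so we assume $0<|\mu|\le|\Phi|$. Implicit constants depend
only on $N$, and primes denote $\partial_s$.

The idea is to write $(v\cdot\nabla v,\ub_{0,\mu})$ as a time derivative plus
small errors, scale by scale. At scales where $v$ is small, we use the transport
of momentum by the flux. At scales where $v$ is large, we use the balance of
angular momentum. This amounts to counting the rotation as part of the energy at
those scales, in the spirit of the logarithmic energy estimate of \cite{GM}.

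Fix a radial $\rho\ge0$ in $C_0^\infty(\{1<r<2\})$ with $\int\rho=1$. Let
$\rho_s(x)=\e^{-2s}\rho(\e^{-s}x)$ and $\Sigma_s=\{\e^s<r<2\e^s\}$. Identify
$\R^2$ with $\C$, and set $\Lambda=\Phi+i\mu$, $D=\|\nabla v\|^2$, and
\begin{gather*}
a(s)=\int\rho_sv\,,\qquad\ell(s)=\int\rho_s\,x^\perp\cdot v\,,\qquad
b(s)=(v\cdot\nabla v,\rho_sx^\perp)\,,\\
d(s)^2=\int_{\Sigma_s}\big(|\nabla v|^2+|\ub_1|^2|v|^2\big)\,,\qquad
h(s)^2=d(s)^2+\int_s^\infty\e^{(s-\sigma)/2}d(\sigma)^2\rd\sigma\,.
\end{gather*}
By \eqref{eq:hardy} and \eqref{eq:hyp},
\[
|a(0)|^2+h(0)^2+\int_0^\infty h^2\rd s\lesssim D\,.
\]
Since $\int_\R\rho_s\rd s=1/(2\pi r^2)$, and the scales $s<0$ involve only
$r<2$, we also have
\begin{equation}\label{eq:rot}
(v\cdot\nabla v,\ub_{0,\mu})=\mu\int_0^\infty b\rd s+O(|\mu|D)\,.
\end{equation}

\begin{lem}\label{lem:moments}
There is a constant $c_0>0$ such that, for $s\ge0$ and almost every $t$,
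\begin{gather}
|a'|+|a''|+\e^{-s}|\ell|+|(\e^{-s}\ell)'|\lesssim d\,,\label{eq:m1}\\
\e^{2s}\partial_ta'=c_0\Lambda a'+f'+n\,,\qquad|f|+|f'|\lesssim d\,,\qquad
|n|\lesssim\e^s(|a|d+d^2)\,,\label{eq:m2}\\
\partial_t\ell=-b+O(\e^{-s}d)\,,\qquad b=\im(a'\bar a)+O(d^2)\,.\label{eq:m3}
\end{gather}
\end{lem}

\begin{proof}
The Poincar\'e inequality gives $\|v-a\|_{L^2(\Sigma_s)}\lesssim\e^sd$. This
implies \eqref{eq:m1}, because each quantity there is the integral of $v$
against a kernel of mean zero.

We have $a'=\int\rho_s\,x\cdot\nabla v$ and
$x\cdot\nabla v_i=\omega x_i^\perp+x\cdot\partial_iv$. The last term integrates
to zero, since $\rho_sx$ is a gradient. Thus
\begin{equation}\label{eq:aprime}
a'=\int\rho_s\,\omega\,x^\perp\,.
\end{equation}
For a unit vector $\mathbf e$, let
\[
\chi_s=\nabla^\perp\big[(\mathbf e\cdot x^\perp)\,g(\e^{-s}r)\big]\,,\qquad
g(r)=\int_r^\infty\rho(\sigma)\frac{\rd\sigma}{\sigma}\,,\qquad c_0=g(0)\,.
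\]
Then $\chi_s=c_0\mathbf e$ for $r\le\e^s$, the fields $\nabla\chi_s$ and
$\partial_s\chi_s$ are supported in $\Sigma_s$, and
$\e^{2s}a'\cdot\mathbf e=-(v,\partial_s\chi_s)$. By \eqref{eq:weak},
\[
\e^{2s}\partial_ta'\cdot\mathbf e=-(\mathbb T,\nabla\partial_s\chi_s)
=-\partial_s(\mathbb T,\nabla\chi_s)\,.
\]
The quadratic part of $\mathbb T$ contributes
$n\cdot\mathbf e=-(v\otimes v-a\otimes a,\nabla\partial_s\chi_s)$, which obeys
the stated bound. In the linear part of $(\mathbb T,\nabla\chi_s)$, everything
is $O(d)$ except
\[
(\ub_{\Phi,\mu}\otimes a+a\otimes\ub_{\Phi,\mu},\nabla\chi_s)
=-c_0(\Phi a+\mu a^\perp)\cdot\mathbf e\,.
\]
This identity holds because, on $\R^2$, the divergence and the curl of
$\ub_{\Phi,\mu}$ are $\Phi$ and $\mu$ times the Dirac mass. We obtain the
equation in \eqref{eq:m2} with $|f|\lesssim d$. By \eqref{eq:irrot}, the linear
part of $(\mathbb T,\nabla\partial_s\chi_s)$ is $O(d)$, so $|f'|\lesssim d$.

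Testing \eqref{eq:weak} with $\rho_sx^\perp$ and using \eqref{eq:irrot} gives
the first part of \eqref{eq:m3}. Finally, by \eqref{eq:aprime},
$b=\int\rho_s\,\omega\,x\cdot v=a'\cdot a^\perp+O(d^2)$.
\end{proof}

Let $z=(a,a',\e^{-s}\ell)$, $Z=\e^sz$ and $m=|Z|$. The number $m(s)$ plays the
role of a Reynolds number of $v$ at the scale $\e^s$, and
$\int_0^\infty m^2\rd s\lesssim\|v\|^2$.

We have $a(s)=-\int_s^\infty a'$ and
$|a(\sigma)|\lesssim|a(s)|+\e^{(\sigma-s)/4}h(s)$ for $\sigma\ge s$. Integrating
\eqref{eq:m2} therefore gives
$\e^s|\partial_ta|\lesssim\e^{-s}h+|a|h+h^2$. The other components of
$\partial_tZ$ obey the same bound by Lemma~\ref{lem:moments}, so
$|\partial_tZ|\lesssim\e^{-s}(1+m)h+h^2$. Since
$\e^s|a'|+|\ell|\lesssim\min(m,\e^sh)$, we obtain
\begin{equation}\label{eq:key}
(\e^s|a'|+|\ell|)\,|\partial_tZ|\lesssim(1+m)h^2\,.
\end{equation}

We now define
\[
\gamma=\min(|\Phi|,\tfrac12)\,,\qquad q=\frac{m^2}{1+m^2}\,,\qquad
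k=1-q^\gamma\,,\qquad G=\gamma\,q^{\gamma/2}(1-q)^{1/2}|z|\,.
\]
We use $\log(1/q)\le4(1-q)q^{-1/4}$, $k\le\gamma\log(1/q)$, and
$(1-q)|z|^2=\e^{-2s}q$. They give
\begin{equation}\label{eq:weights}
k\le1-q\,,\qquad km|z|\le4G\,,\qquad\e^{-s}q\le G/\gamma\,,\qquad
0\le q^\gamma-q\le q^\gamma(1-q)\,.
\end{equation}
Moreover $|z'|\lesssim h$, so that
\begin{equation}\label{eq:kprime}
k'=-2\gamma q^\gamma(1-q)\big(1+O(h/|z|)\big)\,,\qquad|k'||z|\lesssim G+h\,.
\end{equation}
Below, $k$ is differentiated only in products with $a$. Such products are $C^1$
functions of $Z$, so the zeros of $z$ cause no difficulty. All integrals in $s$
are over $(0,\infty)$. Let
\[
Q=\frac1{c_0\Lambda}\int k\,\e^{2s}a'\bar a\rd s\,,\qquad L=\int q\,\ell\rd s\,,
\qquad H=\int G^2\rd s\,,\qquad E=D+\sqrt{HD}\,.
\]
Note that $\int(h^2+Gh)\rd s\lesssim E$.

\begin{lem}\label{lem:correctors}
For almost every $t$,
\[
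\gamma\frac{\mathrm d}{\mathrm dt}\re Q=H+O(E)\,,\qquad
\frac{\mathrm d}{\mathrm dt}(\im Q-L)=\int b\rd s+O(E/\gamma)\,.
\]
\end{lem}

\begin{proof}
We differentiate the three factors of $k\,a'\bar a$ in time. The derivatives of
$\bar a$ and of $k$ contribute at most
\[
k\,\e^s|a'||\partial_tZ|+2\gamma(1-q)\,\e^s|a'||\partial_tZ|\lesssim h^2\,,
\]
by \eqref{eq:key} and \eqref{eq:weights}. For the derivative of $a'$ we use
\eqref{eq:m2}. We have $k|a||n|\lesssim km(|z|h+h^2)\lesssim Gh+h^2$. An
integration by parts and \eqref{eq:kprime} give
\[
\Big|\int k\bar af'\rd s\Big|\lesssim|a(0)|h(0)+\int h(h+G)\rd s\lesssim E\,.
\]
Since $|\Lambda|\ge\gamma$, it follows that
\begin{equation}\label{eq:Qdot}
\frac{\mathrm dQ}{\mathrm dt}=\int k\,a'\bar a\rd s+O(E/\gamma)\,.
\end{equation}
By \eqref{eq:kprime} and $|a|^2=|z|^2+O(h^2)$,
\[
\re\int k\,a'\bar a\rd s=-\frac12k(0)|a(0)|^2-\frac12\int k'|a|^2\rd s
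=\frac H\gamma+O(E)\,.
\]
This proves the first formula.

Next, $|\ell\,\partial_tq|\le2m(1-q)^2|\ell||\partial_tZ|\lesssim h^2$ by
\eqref{eq:key}. Hence \eqref{eq:m3} and \eqref{eq:weights} give
\[
\frac{\mathrm dL}{\mathrm dt}=-\int q\,b\rd s+O(E/\gamma)\,.
\]
By \eqref{eq:Qdot} and \eqref{eq:m3},
$\frac{\mathrm d}{\mathrm dt}\im Q=\int kb\rd s+O(E/\gamma)$. It remains to
estimate $\int(1-k-q)b\rd s$. Its integrand is bounded by
$Cq^\gamma(1-q)(|z|h+h^2)\lesssim Gh/\gamma+h^2$, so it is $O(E/\gamma)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:apriori}]
Let $\epsilon=|\mu|/\gamma\le2N|\mu|/|\Phi|$ and
\[
\mathcal E=\tfrac12\|v\|^2-\mu(\im Q-L)-|\mu|\re Q\,.
\]
Since $\gamma|Q|+|L|\lesssim\int m^2\rd s$, we have
$|\mathcal E-\frac12\|v\|^2|\le C\epsilon\|v\|^2$. By \eqref{eq:energy},
\eqref{eq:hyp}, \eqref{eq:rot} and Lemma~\ref{lem:correctors},
\[
\frac{\mathrm d\mathcal E}{\mathrm dt}
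\le-(1-\delta)D-\epsilon H+C\epsilon\big(D+\sqrt{HD}\big)
\le-(1-\delta-C'\epsilon)D\,.
\]
If $c$ is small enough, then
$\frac14\|v\|^2\le\mathcal E\le\frac34\|v\|^2$ and
$\frac{\mathrm d}{\mathrm dt}\mathcal E\le-\frac12(1-\delta)D$. Integration in
time gives \eqref{eq:apriori}.
\end{proof}

\section{Linearized system}

In this section $\ub=\ub_{\Phi,\mu}$, $\alpha=\mu/2\pi\ne0$ and
$\beta=\Phi/2\pi$, so that $8\pi\Phi/\mu^2=4\beta/\alpha^2$. All spaces are
complexified. By \eqref{eq:irrot}, the linearized operator $\cL:V\to V'$ is
given by
\[
\langle(\lambda+\cL)v,\varphi\rangle=\fa(v,\varphi)
:=\lambda(v,\varphi)+(\nabla v,\nabla\varphi)+(\omega\,\ub^\perp,\varphi)\,.
\]

\begin{prop}\label{prop:linear}
There is $\tau$ as in Theorem~\ref{thm:threshold} such that, for $\varepsilon>0$
and $|\alpha|+|\beta|$ small enough, the following holds.
\begin{enumerate}
\item[(a)] If $|4\beta/\alpha^2-1|\ge\tau+\varepsilon$, there is
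$C=C(\alpha,\beta,\Omega)$ such that $\|\nabla v\|\le C\|(\lambda+\cL)v\|_*$ for
all $v\in V$ and all $\lambda\neq0$ with $\re\lambda\ge0$.
\item[(b)] If $|4\beta/\alpha^2-1|\le\tau-\varepsilon$, then $-\cL$ has an
eigenvalue with $\re\lambda>0$ and $|\lambda|=\exp(-8\pi/|\alpha|+O(1))$.
\end{enumerate}
\end{prop}

We reduce the problem to a $2\times2$ matrix $\sK+\sM$, in which $\sM$ describes
the far field and $\sK$ the obstacle. Throughout, $\re\lambda\ge0$,
$\lambda\ne0$, and $o(1)$ refers to the limit $(\alpha,\beta,\lambda)\to0$.

Let $\Pi$ be the projection onto the angular modes $\pm1$ of the stream function
(or of the vorticity). Let $A_v(s)\in\C^2$ be the mean of $v$ on the circle
$r=\e^s$, and let $w=A_v'$. If $\Pi v=\nabla^\perp(x^\perp\cdot p(s))$, then
\begin{equation}\label{eq:mode1}
A_v=p+\tfrac12p'\,,\qquad\Pi\omega=\tfrac2r\,w\cdot e_\theta\,,\qquad
\|\Pi\omega\|^2_{L^2(r>1)}=4\pi\int_0^\infty|w|^2\rd s\,.
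\end{equation}
The field $(1-\Pi)v$ has zero mean on circles, so it satisfies the Hardy
inequality without logarithm.

\paragraph{The far field}
Suppose that $(\lambda+\cL)v=g$. For
$\varphi=\nabla^\perp(x^\perp\cdot p(s))$ with $p\in C_0^\infty(0,\infty)$, we
have $\|\nabla\varphi\|^2=\pi\int|p''+2p'|^2\rd s$. Testing with these fields
gives
\begin{equation}\label{eq:ode}
(\lambda\e^{2s}-P)w=f''-2f'\quad\text{on }(0,\infty)\,,\qquad
P=\partial_s^2-(2+\beta)\partial_s+\beta+\alpha J\,,
\end{equation}
with $\|f\|_{L^2(\R)}\lesssim\|g\|_*$. We work in an orthonormal basis of $\C^2$
in which $J=\operatorname{diag}(i,-i)$. Let
\[
\xi_\pm=(1+\beta^2/4\mp i\alpha)^{1/2}\,,\qquad\eta_\pm=1+\beta/2-\xi_\pm\,.
\]
Then $\eta_-=\bar\eta_+$, and $\eta=\eta_+$ satisfies
\begin{equation}\label{eq:eta}
\re\eta=\frac\beta2-\frac{\alpha^2}8+O(\beta^2+\alpha^4)\,,\qquad
\im\eta=\frac\alpha2\big(1+O(\alpha^2+\beta^2)\big)\,.
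\end{equation}
For $f=0$, \eqref{eq:ode} reduces to Bessel's equation. Its solutions in
$L^2(0,\infty)$ are $w=\sW F$ with $F\in\C^2$, where
$\sW=\operatorname{diag}(W_+,W_-)$,
\[
W_\pm(s)=(\sqrt\lambda/2)^{-\eta_\pm}\,\phi_\pm(\sqrt\lambda\,\e^s)\,,\qquad
\phi_\pm(x)=\frac{2^{-\beta/2}}{\Gamma(\xi_\pm)}\,x^{1+\beta/2}K_{\xi_\pm}(x)\,.
\]
Uniformly for small $\alpha,\beta$ and $|\arg x|\le\pi/4$, we have
$\phi_\pm(x)=(x/2)^{\eta_\pm}(1+O(|x|))$ for $|x|\le2$, and
$\phi_\pm(x)=O(\e^{-|x|/2})$ for $|x|\ge2$. In particular $W_\pm=1+o(1)$ on
$[0,1]$.

Let $\sM=\operatorname{diag}(M_+,M_-)=\int_0^\infty\sW\rd s$. Up to
normalization, $M_\pm$ are the functions whose zeros give the eigenvalues for
the disk in \cite{M1,H2}, where expansions like \eqref{eq:M} are also used.
Omitting the signs,
\[
\int_{\sqrt\lambda}^\infty\phi\,\frac{\rd x}x
=c(\alpha,\beta)+\frac{1-(\sqrt\lambda/2)^{\eta}}{\eta}
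+O\big(|\lambda|^{(1+\re\eta)/2}\big)\,,
\]
where $c=\int_0^2(\phi-(x/2)^\eta)\frac{\rd x}x+\int_2^\infty\phi\frac{\rd x}x$.
The function $c$ is continuous, and $c_*=c(0,0)$ is real. Since
$1+\eta c=\e^{\eta(c_*+o(1))}$, we obtain
\begin{equation}\label{eq:M}
M_\pm=\frac{\e^{\eta_\pm(\sigma+o(1))}-1}{\eta_\pm}+o(1)\,,\qquad
\sigma=c_*-\log\frac{\sqrt\lambda}2\,,\qquad|\im\sigma|\le\frac\pi4\,.
\end{equation}
If $\re\eta\neq0$, the bounds on $\phi_\pm$ and \eqref{eq:M} also give, with $C$
depending on $\alpha,\beta$,
\begin{equation}\label{eq:W}
\|W_\pm\|_{L^2(0,\infty)}\le C\big(1+|\lambda|^{-\re\eta/2}\big)\le C(1+|M_\pm|)\,.
\end{equation}

\begin{lem}\label{lem:ode}
If $\alpha,\beta,\lambda$ are small and $\re\eta\neq0$, then \eqref{eq:ode} has
a solution $w_0$ with
\[
\|w_0\|_{L^2(0,\infty)}+\Big|\int_0^\infty w_0\rd s\Big|\le C\|f\|_{L^2}\,,
\]
where the integral is improper and $C$ depends only on $\alpha,\beta$.
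\end{lem}

\begin{proof}
We solve each component on the whole line. For the $L^2$ bound, a translation in
$s$ reduces us to $|\lambda|=1$. By the Hahn--Banach theorem it suffices to
prove
\begin{equation}\label{eq:transpose}
\|p\|_{H^2}\le C\|\mathcal Tp\|\,,\qquad
\mathcal Tp=\lambda\e^{2s}p-p''-(2+\beta)p'-(\beta\pm i\alpha)p\,,
\qquad p\in C_0^\infty(\R)\,.
\end{equation}
Let $s_0$ be large. For $p$ supported in $s<-s_0$, \eqref{eq:transpose} holds
because $\e^{2s}$ is small and the characteristic roots $-\eta_\pm$ and
$\eta_\pm-2-\beta$ are not purely imaginary. For $p$ supported in $s>s_0$, it
follows from $\re\lambda\ge0$ through the inequalities
\begin{gather*}
\|\lambda\e^{2s}p-p''\|^2\ge\|\e^{2s}p\|^2+\|p''\|^2-4\|\e^{2s}p\|\|p'\|\,,\\
\|p\|+\|p'\|\le2\e^{-s_0}\big(\|\e^{2s}p\|+\|p''\|\big)\,.
\end{gather*}
A partition of unity then gives \eqref{eq:transpose} for all $p$, with the extra
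term $C\|p\|_{H^1(-s_0-1,s_0+1)}$ on the right.

If this term could not be dropped, compactness would give a nonzero
$p\in H^2(\R)$ with $\mathcal Tp=0$, for some $\lambda$ with $|\lambda|=1$ and
$\re\lambda\ge0$. The decay at $+\infty$ forces $p$ to be a multiple of
$\e^{-(1+\beta/2)s}K_{\xi_\pm}(\sqrt\lambda\,\e^s)$. This function is unbounded
at $-\infty$, a contradiction.

To bound the integral, we return to small $\lambda$. Let
$s_*=-\frac12\log|\lambda|$, and let $\vartheta$ be a smooth step from $0$ on
$s\le0$ to $1$ on $s\ge1$. Test \eqref{eq:ode} with
$\vartheta(s)-\vartheta(s-s_*)$ and with
$\lambda^{-1}\e^{-2s}\vartheta(s-s_*)$, the latter truncated at infinity. This
shows that
\[
(\beta+\alpha J)\int w_0\,\big(\vartheta(s)-\vartheta(s-s_*)\big)\rd s
\qquad\text{and}\qquad\int w_0\,\vartheta(s-s_*)\rd s
\]
are $O(\|w_0\|+\|f\|)$. Since $\beta+\alpha J$ is invertible, the claim follows.
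\end{proof}

\paragraph{The near field}
Let $X$ be the space of solenoidal $\varphi\in H^1_{\rm loc}(\R^2)$ vanishing on
$B$ such that
\[
\nabla\varphi\in L^2\,,\qquad(1-\Pi)\varphi\in L^2\,,\qquad
\Pi\curl\varphi=0\ \text{ for }r>1\,.
\]
By \eqref{eq:mode1}, $A_\varphi$ equals a constant $\varphi_\infty$ for
$s\ge0$. For $s<0$, $\varphi$ vanishes at some point $\theta_0$ of the circle,
so
\[
|A_\varphi|^2=\Big|\frac1{2\pi}\int_0^{2\pi}(\pi-\theta)\,
\partial_\theta\varphi(\theta_0+\theta)\rd\theta\Big|^2
\le\frac\pi6\int_0^{2\pi}|\partial_\theta\varphi|^2\rd\theta\,.
\]
Therefore
\begin{equation}\label{eq:capacity}
\|\nabla\varphi\|^2\ge\int_{-\infty}^0\Big(2\pi|A_\varphi'|^2
+\frac6\pi|A_\varphi|^2\Big)\rd s\ge\sqrt{12}\,|\varphi_\infty|^2\,.
\end{equation}

For $w\in L^2(0,\infty)$, let $R[w]$ be the field equal to $0$ for $r<1$ and to
$\nabla^\perp(x^\perp\cdot p)$ for $r>1$, where $p+\frac12p'=\int_0^sw$ and
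$p(0)=0$. Every $v\in V$ splits as $v=v^\circ+R[w]$, with $w=A_v'$ and
$v^\circ\in X$. Moreover
\begin{equation}\label{eq:closure}
v^\circ_\infty+\int_0^\infty w\rd s=0\,,\qquad
\|\nabla v\|^2=\|\nabla v^\circ\|^2+4\pi\|w\|_{L^2(0,\infty)}^2\,.
\end{equation}

For $\varphi\in X$, put $\varphi^c=\varphi-T_1\Pi\varphi\in V$. Then
$\Pi\varphi^c$ is supported in $r\le2$, and
$\|\nabla\varphi^c\|+\|\varphi^c/r\|\lesssim\|\nabla\varphi\|$. Any element of
$V$ is the sum of some $\varphi^c$ and of a field in $V$ of modes $\pm1$ which
vanishes for $r<1$. Hence $(\lambda+\cL)v=g$ is equivalent to \eqref{eq:ode}
together with
\begin{equation}\label{eq:near}
\fa(v^\circ,\varphi^c)=-\fa(R[w],\varphi^c)+\langle g,\varphi^c\rangle
\qquad\text{for all }\varphi\in X\,.
\end{equation}
Here the $L^2$-products are computed separately on the ranges of $\Pi$ and
$1-\Pi$. Since $\curl v^\circ$ is orthogonal to $\curl T_1\Pi\varphi$,
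\[
\fa(v^\circ,\varphi^c)=(\nabla v^\circ,\nabla\varphi)
+\lambda\big((1-\Pi)v^\circ,(1-\Pi)\varphi\big)
+o(1)\|\nabla v^\circ\|\|\nabla\varphi\|\,.
\]
This form is coercive for the norm
$(\|\nabla\varphi\|^2+|\lambda|\|(1-\Pi)\varphi\|^2)^{1/2}$. The term
$\fa(R[w],\varphi^c)$ involves only the region $1<r<2$, and it is
$O(\|w\|_{L^2(0,1)}\|\nabla\varphi\|)$. So \eqref{eq:near} determines $v^\circ$,
and
\begin{equation}\label{eq:nearbound}
\|\nabla v^\circ\|\lesssim\|w\|_{L^2(0,1)}+\|g\|_*\,.
\end{equation}

For $g=0$ and $w=\sW F$, denote the solution of \eqref{eq:near} by $v_F$, and
set $\sK F=(v_F)_\infty$. The matrix $\sK$ is holomorphic in $\lambda$ for
$\re\lambda>0$. Since $\int_0^\infty A_{\varphi^c}'\rd s=-\varphi_\infty$,
\eqref{eq:mode1} gives
\[
-\fa(R[\sW F],\varphi^c)=4\pi F\cdot\overline{\varphi_\infty}
+o(1)|F|\|\nabla\varphi\|\,.
\]
By coercivity, $\|\nabla v_F\|$ and $|\lambda|^{1/2}\|(1-\Pi)v_F\|$ stay bounded
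as $(\alpha,\beta,\lambda)\to0$. So $v_F$ converges weakly, in the completion of
$X$ for the Dirichlet norm, to the solution $v_F^0$ of
\[
(\nabla v_F^0,\nabla\varphi)=4\pi F\cdot\overline{\varphi_\infty}
\qquad\text{for all }\varphi\in X\,.
\]
Therefore $\sK=\sK_0+o(1)$, where $\sK_0F=(v_F^0)_\infty$. In Cartesian
coordinates $\sK_0$ is real and symmetric, and $0\le\sK_0\le4\pi/\sqrt{12}$ by
\eqref{eq:capacity}. We write its eigenvalues as $\kappa_0\pm\kappa$ and define
\begin{equation}\label{eq:tau}
\tau=\Big(\frac1{16}+\frac{\kappa^2}{\pi^2}\Big)^{1/2}.
\end{equation}
Since $|\kappa|\le\pi/\sqrt3$, we have $\frac14\le\tau<\frac23$. For the unit
disk, $\varphi_\infty=0$ on $X$, so $\sK_0=0$ and $\tau=\frac14$. We shall use
the identity
\begin{equation}\label{eq:det}
\det(\sK_0+\varsigma-yJ)=(\varsigma+\kappa_0)^2+y^2-\kappa^2\,.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
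For an integer $j$, let
\[
y_j=\im\frac{2\pi ij}\eta=\frac{2\pi j\re\eta}{|\eta|^2}\,,\qquad
\varsigma_j=\sigma-\re\frac{2\pi ij}\eta\,.
\]
If $y_j$ and $\varsigma_j$ stay bounded, then \eqref{eq:M} and
$\eta_-=\bar\eta$ give
\begin{equation}\label{eq:resonance}
\sM=\varsigma_j-y_jJ+o(1)\,.
\end{equation}
If $\beta=O(\alpha^2)$, then \eqref{eq:eta} gives
\begin{equation}\label{eq:y}
y_j=j\pi\big(4\beta/\alpha^2-1+o(1)\big)\,.
\end{equation}

(b) Consider any sequence $(\alpha,\beta)\to0$ in the region (b), and let
$j=\operatorname{sign}\alpha$. Along a subsequence, $y_j\to y$ with
$|y|\le\pi(\tau-\varepsilon)$. Also
$\re(2\pi ij/\eta)=4\pi/|\alpha|+O(1)$. We use $\varsigma=\varsigma_j$ as a
variable in place of $\lambda$. The strip $|\im\varsigma|<\pi/4$ corresponds to
$\re\lambda>0$, and $|\lambda|=\exp(-8\pi/|\alpha|+O(1))$ on its compact
subsets.

By \eqref{eq:resonance}, $\det(\sK+\sM)$ converges locally uniformly to the
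polynomial \eqref{eq:det}. Since $y^2-\kappa^2<\pi^2/16$, this polynomial has a
zero in the open strip. By Hurwitz's theorem, far enough along the subsequence
there are $\lambda$ and $F\ne0$ with $(\sK+\sM)F=0$.

Set $v=v_F+R[\sW F]$. For $s\geq0$ its circular mean is
$-\int_s^\infty\sW F$, which decays faster than any exponential. By
\eqref{eq:mode1}, $\Pi v=O(r^{-2})$, so $v\in V\setminus\{0\}$. It satisfies
\eqref{eq:ode} and \eqref{eq:near} with $g=0$, and so it is an eigenfunction.

(a) We claim that $(\sK+\sM)^{-1}$ is uniformly bounded for small
$(\alpha,\beta,\lambda)$ in the region (a). Otherwise, along some sequence
tending to $0$, there are unit vectors $F$ with $(\sK+\sM)F\to0$. After passing
to a subsequence, one of $M_\pm$ is bounded.

By \eqref{eq:M}, there are then integers $j$, varying along the sequence, for
which $\varsigma_j$ and $y_j$ are bounded. We have $j\neq0$ because
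$\re\sigma\to\infty$. Thus $\re\eta=O(|\eta|^2)$, and \eqref{eq:eta} forces
$\beta=O(\alpha^2)$. By \eqref{eq:y}, any limit point $(\varsigma,y)$ of
$(\varsigma_j,y_j)$ satisfies $|y|\ge\pi(\tau+\varepsilon)$. By
\eqref{eq:resonance} it is a zero of \eqref{eq:det}. Hence
$|\im\varsigma|^2=y^2-\kappa^2>\pi^2/16$, which contradicts
$|\im\sigma|\le\pi/4$. This proves the claim, say for $|\lambda|\le\lambda_0$.

Now fix $(\alpha,\beta)$, and note that $\re\eta\neq0$ by \eqref{eq:eta}. Let
$(\lambda+\cL)v=g$ with $|\lambda|\le\lambda_0$. Then $w=w_0+\sW F$, with $w_0$
from Lemma~\ref{lem:ode}. By \eqref{eq:nearbound} and \eqref{eq:capacity},
$v^\circ_\infty=\sK F+O(\|g\|_*)$. So \eqref{eq:closure} gives
$(\sK+\sM)F=O(\|g\|_*)$, and therefore $|F|+|\sM F|\lesssim\|g\|_*$. The
estimate follows from \eqref{eq:W}, \eqref{eq:nearbound} and
\eqref{eq:closure}.

For $|\lambda|\ge\lambda_0$, \eqref{eq:hardy} gives
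\[
|\fa(v,v)|\ge2^{-1/2}\big(\|\nabla v\|^2+|\lambda|\|v\|^2\big)
-C(|\alpha|+|\beta|)\|\nabla v\|\big(\|\nabla v\|+\|v\|\big)\,.
\]
This is at least $\frac12\|\nabla v\|^2$ when $|\alpha|+|\beta|$ is small in
terms of $\lambda_0$, which completes the proof.
\end{proof}

\section{Asymptotic stability and instability}

We first show that finite dissipation implies decay. The test fields of the next
lemma replace the adjoint semigroup used in \cite{Gu}.

\begin{lem}\label{lem:extension}
For $g\in L^2_\sigma(\Omega)$ there is
$y\in C([0,\infty);L^2_\sigma)\cap L^2_{\rm loc}([0,\infty);V)$ with $y(0)=g$
and
\[
\sup_t\|y\|^2+\int_0^\infty\big(\|\nabla y\|^2+\|y/r\|^2
+\|\partial_ty\|_*^2\big)\rd t\le C\|g\|^2\,.
\]
For $t\ge1$, $y(t)$ vanishes on $\{r<\sqrt t/2\}$.
\end{lem}

\begin{proof}
Write $g=g_0+\sum_{j\ge2}g_j$, where $g_0=g-T_4g$ and
$g_j=T_{2^j}g-T_{2^{j+1}}g$. Then $\|g_0\|^2+\sum\|g_j\|^2\lesssim\|g\|^2$. Let
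$\mathcal A$ be the Stokes operator. Let $\varrho$ be a radial mollifier
supported in $r\le\frac12$, and let $\varrho^t=t^{-1}\varrho(\cdot/\sqrt t)$. We
set
\[
y=(1-t)_+\,\e^{-t\mathcal A}g_0+\sum_{j\ge2}(1-4^{-j}t)_+\,\varrho^t*g_j\,.
\]
Since $g_0$ is supported in $r\le8$, \eqref{eq:hardy} gives
$\|\e^{-t\mathcal A}g_0\|_*\le\|g_0\|_*\lesssim\|g_0\|$. The first term of $y$
therefore satisfies the estimate, by the energy equality for $\mathcal A$ and
\eqref{eq:hardy}.

The $j$-th term is supported in $\{2^{j-1}\le r\le2^{j+3},\ t\le4^j\}$. This
gives the support property and the bound on $y/r$. These annuli have bounded
overlap, so the remaining bounds can be proved term by term.

We have $\partial_t\varrho^t=-\dv(x\varrho^t/2t)$. Plancherel's theorem and
$\nabla\hat\varrho(0)=0$ give
\[
\int_0^\infty\Big(\|\nabla\varrho^t*g_j\|^2
+\Big\|\frac{x\varrho^t}{2t}*g_j\Big\|^2\Big)\rd t\lesssim\|g_j\|^2\,.
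\]
Finally, differentiating the time cutoff produces $4^{-j}\varrho^t*g_j$ for
$t<4^j$. This field has zero mean. Its product with $\varphi$ is thus at most
$C2^{-j}\|g_j\|$ times the $L^2$-norm of $\nabla\varphi$ on the annulus, and
$\int_0^{4^j}4^{-j}\rd t=1$.
\end{proof}

\begin{lem}\label{lem:decay}
Suppose that $\ub=\ub_{\Phi,\mu}+\ub_1$ satisfies the first condition in
\eqref{eq:hyp}, and let $v$ be a weak solution. For $0\le t_0<T$,
\begin{equation}\label{eq:decay}
\|v(T)\|\le C\|v(t_0)\|_{L^2(r>R)}
+C\Big(1+\sup_{[t_0,T]}\|v\|\Big)\Big(\int_{t_0}^T\|\nabla v\|^2\Big)^{1/2},
\end{equation}
where $R=\frac12\sqrt{T-t_0}$ if $T-t_0\ge1$, and $R=0$ otherwise. In
particular, if $\sup_t\|v\|$ and $\int_0^\infty\|\nabla v\|^2$ are finite, then
$\|v(t)\|\to0$.
\end{lem}

\begin{proof}
By \eqref{eq:irrot} and Ladyzhenskaya's inequality
$\|v\|_{L^4}^2\lesssim\|v\|\|\nabla v\|$, we have for $\varphi\in V$
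\[
|(\mathbb T,\nabla\varphi)|\lesssim(1+\|v\|)\|\nabla v\|
\big(\|\nabla\varphi\|+\|\varphi/r\|\big)\,.
\]
Apply Lemma~\ref{lem:extension} to $g=v(T)$, and test \eqref{eq:weak} with
$y(T-t)$ on $(t_0,T)$. This gives
\[
\|v(T)\|^2\le\big(v(t_0),y(T-t_0)\big)
+C\Big(1+\sup_{[t_0,T]}\|v\|\Big)\Big(\int_{t_0}^T\|\nabla v\|^2\Big)^{1/2}\|v(T)\|\,,
\]
and \eqref{eq:decay} follows. For the last claim, let $T\to\infty$ and then
$t_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Combine \eqref{eq:apriori} with Lemma~\ref{lem:decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Let $\cL$ be the linearization at $\ub_{\Phi,\mu}$. Since $\ub_{\Phi,\mu}$ is
bounded and vanishes at infinity, $\lambda+\cL:V\to V'$ is a compact
perturbation of $\lambda+\mathcal A$. It is therefore Fredholm of index zero for
$\lambda\notin(-\infty,0]$.

(a) By Proposition~\ref{prop:linear}(a), $\lambda+\cL$ is invertible for
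$\re\lambda>0$, and $\|\nabla(\lambda+\cL)^{-1}g\|\le C\|g\|_*$ there. By the
Laplace transform and the Paley--Wiener theorem, the solution of
$\partial_tz+\cL z=g$ with $z(0)=0$ satisfies
\[
\int_0^T\|\nabla z\|^2\rd t\le C\int_0^T\|g\|_*^2\rd t\,,
\]
with $C$ independent of $T$. We apply this to $z=v-y$, where $y$ is given by
Lemma~\ref{lem:extension} with $y(0)=v_0$. Note that
$\|\cL y\|_*\lesssim\|\nabla y\|+\|y/r\|$, and that the terms containing
$\ub-\ub_{\Phi,\mu}$ are $O(\varepsilon_1\|\nabla v\|)$ in the norm
$\|\cdot\|_*$.

Let $\mathcal M=\sup_{[0,T]}\|v\|$ and
$\mathcal D=(\int_0^T\|\nabla v\|^2)^{1/2}$. Together with \eqref{eq:decay}, we
obtain
\[
\mathcal D\le C\|v_0\|+C(\varepsilon_1+\mathcal M)\mathcal D\,,\qquad
\mathcal M\le C\|v_0\|+C(1+\mathcal M)\mathcal D\,.
\]
For small $\varepsilon_1$, continuity in $T$ gives
$\mathcal M+\mathcal D\le C\|v_0\|$ for all $T$. Lemma~\ref{lem:decay} then
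gives the decay.

(b) The eigenvalue is provided by Proposition~\ref{prop:linear}(b). For the
nonlinear statements we use the standard cone argument; compare \cite{He}. The
time-one map $S$ of \eqref{eq:weak} is $C^1$ on $L^2_\sigma$, with
$S'(0)=\e^{-\cL}$. The semigroup $\e^{-t\cL}$ is analytic, and the spectrum of
$-\cL$ off $(-\infty,0]$ is discrete. So there are a nonzero spectral projection
$\mathcal P$ of finite rank, numbers $1<\rho_1<\rho_2$, and an equivalent norm
$|\cdot|$ such that
\[
|\e^{-\cL}\mathcal Pv|\ge\rho_2|\mathcal Pv|\,,\qquad
|\e^{-\cL}(1-\mathcal P)v|\le\rho_1|(1-\mathcal P)v|\,.
\]
Let $\mathcal C=\{v:|\mathcal Pv|>|(1-\mathcal P)v|\}$, and let $U$ be a small
closed ball around $0$. If $v,\tilde v\in U$ and $v-\tilde v\in\mathcal C$, then
\[
Sv-S\tilde v\in\mathcal C\,,\qquad
|\mathcal P(Sv-S\tilde v)|\ge\rho_1|\mathcal P(v-\tilde v)|\,.
\]
Hence two orbits which remain in $U$ forever cannot differ by an element of
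$\mathcal C$. Taking $\tilde v=0$ proves Lyapunov instability.

Now let $\partial\Omega$ be smooth. The data with $\|v(t)\|\to0$ lie in the
union of the closed sets
\[
E_n=\{v_0:S^jv_0\in U\text{ for all }j\ge n\}\,,\qquad n\ge1\,.
\]
Suppose that some $E_n$ has an interior point $v_0$, which we may take in $V$.
Then the range of $(S^n)'(v_0)$ misses the open cone $\mathcal C$, so it is not
dense. Consequently the adjoint of the linearized equation along $v$ has a
solution $z$ with $z(n)\ne0$ and $z(0)=0$. This solution is strong for $t<n$ and
satisfies
\[
\|-\partial_tz+\mathcal Az\|\le2\|\ub+v\|_{L^\infty}\|\nabla z\|\,.
\]
Since $v_0\in V$, we have $v\in L^2(0,n;H^2)\subset L^2(0,n;L^\infty)$.

The backward uniqueness theorem of Bardos and Tartar \cite{BT} states that a
strong solution of
$\|\partial_tz+\mathcal Az\|\le\nu(t)\|(1+\mathcal A)^{1/2}z\|$, with
$\nu\in L^2$, vanishes identically if it vanishes at the final time. Applying it
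with time reversed gives $z=0$ on $[0,n)$, and so $z(n)=0$ by continuity. This
contradiction shows that each $E_n$ is nowhere dense.
\end{proof}

\end{document}
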